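\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sF}{\mathsf{F}}

\title[Dimension of collapsed limits of super Ricci flow]{Dimension of collapsed limits of super Ricci flow via heat kernel information}
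\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study limits of super Ricci flows on closed manifolds, with no curvature bound and no non-collapsing assumption. We prove that the tangent flow is Euclidean almost everywhere, and that its dimension is constant on almost every time-slice. For Ricci flow, and more generally when the M\"uller quantity is non-negative, the dimension is also constant in time, and it drops exactly when the sequence collapses.
\end{abstract}

\maketitle

\section{Background}

This paper gives parabolic counterparts of the theorems of Cheeger-Colding and Colding-Naber on the regular points and the dimension of collapsed Ricci limit spaces (see Theorems \ref{thm:main1} and \ref{thm:main2} below). We begin with the setting and the earlier results.

\subsection{Super Ricci flow}

We use the reverse time parameter $\tau$ throughout, and the letters $s,t,\sigma$ denote values of $\tau$. For a family of metrics $(M,g(\tau))_{\tau\in[0,T]}$, put
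\[
h:=\frac12\partial_\tau g,\qquad H:=\tr h.
\]
The family is a \emph{backward super Ricci flow} if $\ric\geq h$. This notion is due to McCann-Topping \cite{MT}. It includes backward Ricci flow, where $\ric=h$, and static manifolds of non-negative Ricci curvature. The \emph{M\"uller quantity} \cite{M} of a vector $V$ is
\[
\mathcal{D}(V):=-\partial_\tau H-\Delta H-2|h|^2+4\Div h(V)-2\langle\nabla H,V\rangle+2(\ric-h)(V,V).
\]
We write $\mathcal{D}\geq0$ if it is non-negative for all $V$. This condition implies $\ric\geq h$, and $\mathcal D$ vanishes along Ricci flow.

A guiding question is how much of the theory of lower Ricci curvature bounds survives along such flows. Kunikawa-Sakurai \cite{KS1} carried over the Souplet-Zhang gradient estimate and Liouville theorem, assuming $\mathcal{D}\geq0$, $H\geq 0$ and a trace Harnack inequality. In the static theory, gradient estimates are the first step towards the structure of limit spaces. That structure is our subject.

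\subsection{Structure of limits}

Consider a Gromov-Hausdorff limit of $n$-manifolds with a lower Ricci curvature bound. Cheeger-Colding \cite{CC} proved that at almost every point the tangent cone is unique and equal to some $\R^k$, and that the dimension is at most $n-1$ if the volume collapses. They conjectured that $k$ does not depend on the point. Colding-Naber \cite{CN} proved this conjecture, and Bru\`e-Semola \cite{BS} extended the result to RCD spaces.

The parabolic counterpart of Gromov's compactness theorem is due to Bamler \cite{B2}. Every sequence of pointed super Ricci flows on closed $n$-manifolds has a subsequence that converges, in the $\mathbb F$-sense, to a \emph{metric flow}. No volume assumption is needed for this. The structure of the limit is understood when the pointed Nash entropy is bounded from below:

\begin{thm}[\cite{B3}]\label{thm:Bamler}
An $\mathbb F$-limit of closed $n$-dimensional Ricci flows with uniformly bounded Nash entropy at the base points is a smooth $n$-dimensional Ricci flow spacetime away from a set of parabolic codimension at least four.
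\end{thm}

Fang-Li \cite{FL} have developed this theory further. Kunikawa-Sakurai \cite{KS2} extended its almost splitting and quantitative stratification theorems to flows with $\mathcal D\geq0$. All these works assume the entropy bound. Collapsing Ricci flows have been studied under curvature bounds (see e.g.\ \cite{L}). Without such bounds, to our knowledge, it was not known whether a collapsed limit has regular points, or whether it has a well-defined dimension.

\section{Main results}

Here we state the structure theorems, and then the estimate on which they rest. All manifolds are closed, connected and $n$-dimensional.

\subsection{Dimension of limits}

We write $M_s:=M\times\{s\}$, and $\tau(x)$ for the time of a space-time point $x$. For $t>\tau(x)$, let
\[
\nu_{x;t}=e^{-f_x}\,d\vol_{g(t)}
\]
be the conjugate heat kernel measure on $M_t$ based at $x$. The \emph{pointed Nash entropy} is
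\[
\mathcal N_x(t):=\int f_x\,d\nu_{x;t}-\frac n2\log\bigl(4\pi e\,(t-\tau(x))\bigr).
\]

An $\mathbb F$-limit $(\X,\nu_t)$ consists of metric spaces $\X_t$, conjugate heat kernel measures $\nu_{x;t}$, and the limits $\nu_t$ of the measures based at the base points. A \emph{tangent flow} at $x\in\X$ is an $\mathbb F$-limit of parabolic blow-ups of $(\X,\nu_{x;t})$ at $x$. Tangent flows always exist. We recall what we need about these notions in Subsection \ref{sec:conv}. Our first main result is the following:

\begin{thm}\label{thm:main1}
Let $(M^j,g^j(\tau))_{\tau\in[0,T]}$ be backward super Ricci flows with base points $o_j\in M^j_0$, which $\mathbb F$-converge to $(\X,\nu_t)$. Then there is a measurable function
\[
k:(0,T)\to\{0,1,\dots,n\}
\]
with the following property. For almost every $t$ and $\nu_t$-almost every $x\in\X_t$, the tangent flow at $x$ is unique, and it is the static Euclidean space $\R^{k(t)}$.
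\end{thm}

In general $k(t)$ can jump up or down (see Subsection \ref{sec:examples}). Our second main result says that the M\"uller quantity prevents this.

\begin{thm}\label{thm:main2}
In Theorem \ref{thm:main1}, assume in addition that $\mathcal D\geq0$ for every $j$. Then we have the following:
\begin{enumerate}
\item the function $k(t)$ is almost everywhere equal to a constant $k$;
\item for each $t\in(0,T)$, the sequence $\mathcal N_{o_j}(t)$ is bounded if $k=n$, and it tends to $-\infty$ if $k\leq n-1$.
\end{enumerate}
\end{thm}

Since $\mathcal D=0$ along Ricci flow, we conclude:

\begin{cor}
Every $\mathbb F$-limit of closed $n$-dimensional Ricci flows has a well-defined dimension $k\in\{0,\dots,n\}$: its tangent flow is $\R^k$ at almost every point of space-time. One has $k=n$ if and only if the sequence is non-collapsed.
\end{cor}

For an ancient flow, a \emph{blow-down} is an $\mathbb F$-limit of $\lambda_j^{-2}g(\lambda_j^2\tau)$ with $\lambda_j\to\infty$, based at a fixed point $o\in M_0$. When $\mathcal D\geq0$, the function $\mathcal N_o$ is non-increasing (see Subsection \ref{sec:time}). Applying Theorem \ref{thm:main2} on each interval $[0,T]$, we obtain:

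\begin{cor}
Let $(M,g(\tau))_{\tau\in[0,\infty)}$ satisfy $\mathcal D\geq0$. Then each blow-down has a well-defined dimension. It equals $n$ if $\mathcal N_o$ is bounded, and it is at most $n-1$ otherwise.
\end{cor}

\subsection{Scale-independent estimates}

We next describe the main analytic ingredient. Let $\Ent(\cdot\,|\,\cdot)$ denote relative entropy. For $\tau(x)<s<t$ and $r>0$, set
\[
J_x(s,t):=\int\Ent(\nu_{y;t}\,|\,\nu_{x;t})\,d\nu_{x;s}(y),\qquad
J^r_x(s):=\frac1{r^2}\int_{r^2}^{2r^2}J_x(s,s+a)\,da .
\]
Thus $J_x(s,t)$ is the mutual information between the positions at times $s$ and $t$ of Brownian motion started at $x$. On $\R^k$ it equals $\frac k2\log\frac{t-\tau(x)}{t-s}$, so that $J^r_x(s)=k\log(1/r)+O(1)$ as $r\to0$. The next theorem shows that this divergent quantity varies only by a bounded amount in space and in time.

\begin{thm}\label{thm:estimate}
Let $(M,g(\tau))_{\tau\in[0,T]}$ be a backward super Ricci flow, and let $o\in M_0$. Let $0<s_0<s_1<s_2<T$ and $0<4r^2\leq T-s_2$. Then there is a constant $C$, depending only on $n,s_0,s_1,s_2,T$, such that:
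\begin{enumerate}
\item we have
\[
\iint\left|\int_{s_1}^{s_2}\bigl(J^r_y(s)-J^r_{y'}(s)\bigr)\,ds\right|d\nu_{o;s_0}(y)\,d\nu_{o;s_0}(y')\leq C;
\]
\item if $\mathcal D\geq0$, then
\[
\int_{s_1}^{s_2}\left|\frac d{ds}J^r_o(s)\right|ds\leq C .
\]
\end{enumerate}
\end{thm}

\begin{rem}
It follows from the definitions that
\begin{equation}\label{eq:JN}
J_o(s,t)=\frac n2\log\frac t{t-s}+\mathcal N_o(t)-\int\mathcal N_y(t)\,d\nu_{o;s}(y).
\end{equation}
Hence the second estimate says that the average Nash entropy at scale $r$ changes by a bounded amount over a macroscopic time, however small $r$ is.
\end{rem}

Section \ref{sec:info} collects the tools on smooth flows. Theorem \ref{thm:estimate} is proved in Section \ref{sec:est}, and Theorems \ref{thm:main1} and \ref{thm:main2} in Section \ref{sec:proof}. In Section \ref{sec:comp} we compare our method with earlier ones, and give examples.

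\section{Heat kernel information}\label{sec:info}

In this section $(M,g(\tau))_{\tau\in[0,T]}$ is a backward super Ricci flow. We relate the Fisher information of its heat kernel to almost splitting maps.

\subsection{Basics of the heat kernel}

Put $\Box:=\partial_\tau+\Delta$. By a \emph{solution} we mean a solution of $\Box u=0$. Let $K(x;z)$ be the density of $\nu_{x;\tau(z)}$ at $z$, and put $P_t\phi(x):=\int\phi\,d\nu_{x;t}$. Let $X_\tau$ be the diffusion generated by $\Delta_{g(\tau)}$, with filtration $\mathcal F_\tau$. We write $\E_x$ for the expectation when it starts at $x$. Then $X_t$ has law $\nu_{x;t}$, and
\[
\frac d{dt}\int\phi\,d\nu_{x;t}=\int\Box\phi\,d\nu_{x;t}.
\]
The Bochner formula reads
\begin{equation}\label{eq:Bochner}
\Box\langle\nabla u,\nabla v\rangle=2B(u,v)+\langle\nabla\Box u,\nabla v\rangle+\langle\nabla u,\nabla\Box v\rangle,
\end{equation}
where
\[
B(u,v):=\langle\nabla^2u,\nabla^2v\rangle+(\ric-h)(\nabla u,\nabla v)
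\]
is a non-negative symmetric bilinear form.

We use the following known facts, in which $x,y\in M_s$ and $\theta:=t-s>0$. The damped parallel transport $Q:T_xM\to T_{X_t}M$ has norm at most one, and
\begin{equation}\label{eq:Q}
\nabla P_t\phi(x)=\E_x[Q^*\nabla\phi(X_t)]
\end{equation}
(see \cite{ACT}, \cite{Ch}). Moreover,
\begin{gather}
2\theta\,|\nabla P_t\phi|^2(x)\leq\Var_{\nu_{x;t}}(\phi)\leq2\theta\,P_t|\nabla\phi|^2(x),\label{eq:Poincare}\\
(P_t\phi(y))^2\leq e^{d_s(x,y)^2/2\theta}\,P_t\phi^2(x),\label{eq:Harnack}\\
P_te^{\lambda\phi}(x)\leq e^{\lambda P_t\phi(x)+\lambda^2\theta}\quad\text{for $1$-Lipschitz $\phi$ and $\lambda\in\R$},\label{eq:subG}\\
\iint d_t^2\,d\nu_{x;t}\,d\nu_{x;t}\leq c_n\theta,\qquad c_n:=\frac{(n-1)\pi^2}2+4 .\label{eq:conc}
\end{gather}
For \eqref{eq:Poincare} and \eqref{eq:Harnack}, see \cite{Ch}, \cite{HN}. Inequality \eqref{eq:subG} holds because the martingale $P_t\phi(X_\tau)$ has quadratic variation at most $2\theta$. Inequality \eqref{eq:conc} is due to Bamler \cite{B1}.

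For the diffusion started at $x$, put $\sa:=\nabla_x\log K(x;X_t)\in T_xM$. Then
\[
\nabla P_t\phi(x)=\E_x[\phi(X_t)\sa].
\]
We define the normalized \emph{Fisher information} and its trace by
\[
\sF(x;t):=2\theta\,\E_x[\sa\otimes\sa],\qquad \sd(x;t):=\tr\sF(x;t).
\]
By the Bismut formula \cite{Ch}, for a unit vector $e$, the variable $\langle\sa,e\rangle$ is a conditional expectation of a stochastic integral with quadratic variation at most $1/2\theta$. Therefore
\begin{equation}\label{eq:Fisher}
0\leq\sF\leq g,\qquad 0\leq\sd\leq n,\qquad \E_x|\sa|^4\leq n^2/\theta^{2}
\end{equation}
(cf.\ Proposition 4.2 in \cite{B1}). For a positive solution $w$ we have $\Box(w\log w)=|\nabla w|^2/w$. Applying this to $K(\cdot\,;z)$ gives
\begin{equation}\label{eq:deBruijn}
J_x(s,t)=\int_{\tau(x)}^s\frac{\E_x\,\sd(X_\sigma;t)}{2(t-\sigma)}\,d\sigma\leq\frac n2\log\frac{t-\tau(x)}{t-s}
\end{equation}
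for every space-time point $x$ with $\tau(x)<s<t$.

\subsection{Frames}

For a solution $u$ with values in $\R^k$, we put
\[
A:=(\langle\nabla u_i,\nabla u_l\rangle)_{i,l},\qquad |\nabla u|^2:=\tr A,
\]
\[
\gap(u;x,t):=\E_x|\nabla u|^2(X_t)-|\nabla u|^2(x).
\]
By \eqref{eq:Bochner}, the gap is a non-negative quadratic form in $u$, and it is non-decreasing in $t$. By \eqref{eq:Q},
\begin{equation}\label{eq:gap}
\gap(u;x,t)=\E_x\bigl[|\nabla u|^2-|Q^*\nabla u|^2\bigr]+\E_x|Q^*\nabla u-\nabla u(x)|^2,
\end{equation}
where $\nabla u$ without an argument is evaluated at $X_t$.

A \emph{$(k,\Lambda,\delta,r)$-frame at $x$} is a solution $u:M\times[\tau(x),\tau(x)+r^2]\to\R^k$ such that
\[
|\nabla u|\leq\Lambda,\qquad A(x)=I_k,\qquad\gap(u;x,\tau(x)+r^2)\leq\delta .
\]
This forces $k\leq n$. A frame remains a frame if we decrease $r$, or if we drop a component. We allow $k=0$.

\begin{lem}\label{lem:frame}
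Let $u$ be a $(k,\Lambda,\delta,r)$-frame at $x$. Put $\epsilon:=3\Lambda\sqrt\delta$, and let $\tau(x)<s<t\leq\tau(x)+r^2$. Then
\[
\E_x|A(X_t)-I_k|\leq\epsilon,\qquad \sd(x;t)\geq \frac k{1+\delta}.
\]
Moreover, for all $\xi\in\R^k$,
\begin{equation}\label{eq:char}
\int\left|\int e^{\sqrt{-1}\,\xi\cdot(u(z)-u(y))}\,d\nu_{y;t}(z)-e^{-|\xi|^2(t-s)}\right|d\nu_{x;s}(y)\leq\epsilon|\xi|^2(t-s).
\end{equation}
\end{lem}

\begin{proof}
We use the Hilbert-Schmidt norm. Let $A'$ be the Gram matrix of the vectors $Q^*\nabla u_i(X_t)$. The matrix $A(X_t)-A'$ is non-negative, so its norm is at most its trace. Also $|A'-I_k|\leq2\Lambda|Q^*\nabla u-\nabla u(x)|$. The gap is at most $\min\{\delta,\Lambda^2\}$, so \eqref{eq:gap} yields the first inequality.

Put $e_i:=\nabla u_i(x)$ and $\theta:=t-\tau(x)$. Then
\[
1=\E_x[(u_i(X_t)-u_i(x))\langle\sa,e_i\rangle],
\]
and $u_i(X_t)$ has variance at most $2\theta(1+\delta)$ by \eqref{eq:Poincare}. The Cauchy-Schwarz inequality gives $\sF(e_i,e_i)\geq1/(1+\delta)$. Summing over $i$ gives the second inequality.

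Finally, the $\sigma$-derivative of
\[
e^{-|\xi|^2(t-\sigma)}\int e^{\sqrt{-1}\,\xi\cdot(u-u(y))}\,d\nu_{y;\sigma}
\]
has modulus at most $|\xi|^2\int|A-I_k|\,d\nu_{y;\sigma}$. Integrating over $\sigma\in[s,t]$ and over $y$, we obtain \eqref{eq:char}.
\end{proof}

Conversely, Fisher information produces frames. For $\tau(y)+r^2<t$ we set
\[
\Gamma(y;r,t):=\frac{\E_y\,\sd(X_{\tau(y)+r^2};t)}{2(t-\tau(y)-r^2)}-\frac{\sd(y;t)}{2(t-\tau(y))}.
\]

\begin{lem}\label{lem:rank}
We have $\Gamma\geq0$. Furthermore, for each $c\in(0,1)$ there is an integer $\Lambda=\Lambda(n,c)$ with the following property. Suppose that $\sF(y;t)$ has $k$ eigenvalues at least $c$, and that $r^2\leq\theta/2$, where $\theta:=t-\tau(y)$. Then there is a $(k,\Lambda,\delta,r)$-frame at $y$ with
\[
\delta=\Lambda\left(\theta\,\Gamma(y;r,t)+\frac{r^2}\theta\right).
\]
\end{lem}

\begin{proof}
By scaling we may assume $\theta=1$. Put $s':=\tau(y)+r^2$. Let $Q$ be the transport up to time $s'$, and let $\sa'$ be the gradient of $\log K(\cdot\,;X_t)$ at $X_{s'}$. Applying \eqref{eq:Q} to $K(\cdot\,;z)$, we see that $\E_y[Q^*\sa'\,|\,X_t]=\sa$. Hence
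\begin{equation}\label{eq:Gamma}
\Gamma=\E_y|\sa'|^2-\E_y|\sa|^2=\E_y\bigl[|\sa'|^2-|Q^*\sa'|^2\bigr]+\E_y|Q^*\sa'-\sa|^2\geq0 .
\end{equation}

Now let $r^2\leq 1/2$, and let $v:=P_t\phi$ with $|\phi|\leq L$. By \eqref{eq:Poincare} we have $|\nabla v|\leq L$ up to time $s'$. We estimate the two terms of \eqref{eq:gap}.

We have $\nabla v(X_{s'})=\E_y[\phi(X_t)\sa'\,|\,\mathcal F_{s'}]$. By Jensen's inequality for the non-negative form $|\cdot|^2-|Q^*\cdot|^2$, the first term is at most $L^2\Gamma$.

For the second term, we regard $\sa$ as a function on $M_t$ with values in $T_yM$, and write
\[
Q^*\nabla v(X_{s'})=\E_y[\phi(X_t)(Q^*\sa'-\sa)\,|\,\mathcal F_{s'}]+P_t(\phi\sa)(X_{s'}).
\]
The first summand has mean square at most $L^2\Gamma$ by \eqref{eq:Gamma}. The second summand has mean $\nabla v(y)$. By both inequalities in \eqref{eq:Poincare}, its variance is at most
\[
\frac{r^2}{1-r^2}\,\E_y|\phi\sa|^2\leq nL^2r^2.
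\]
Therefore
\begin{equation}\label{eq:gapv}
\gap(v;y,s')\leq3L^2\Gamma+2nL^2r^2 .
\end{equation}

Let $e_1,\dots,e_k$ be orthonormal eigenvectors of $\sF(y;t)$ with eigenvalues at least $c$. Put $\phi_i:=\langle\sa,e_i\rangle1_{\{|\sa|\leq L\}}$ and $v_i:=P_t\phi_i$. By \eqref{eq:Fisher},
\[
\left|\nabla v_i(y)-\tfrac12\sF e_i\right|\leq n^2/L^2.
\]
For a suitable $L=L(n,c)$, the Gram matrix $A_0$ of the vectors $\nabla v_i(y)$ is thus at least $c^2/16$. By \eqref{eq:gapv}, the map $A_0^{-1/2}(v_1,\dots,v_k)$ is the required frame.
\end{proof}

The quantity $\Gamma$ is small on average. Indeed, $\E_x\Gamma(X_\sigma;r,t)$ is the increment over $[\sigma,\sigma+r^2]$ of the non-negative function $\E_x\sd(X_\sigma;t)/2(t-\sigma)$. For $r^2\leq(t-s)/2$, telescoping and \eqref{eq:Fisher} give
\begin{equation}\label{eq:Gammaint}
\int_{\tau(x)}^s\E_x\Gamma(X_\sigma;r,t)\,d\sigma\leq\frac{nr^2}{t-s}.
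\end{equation}

\section{Proof of the scale-independent estimates}\label{sec:est}

In this section we prove Theorem \ref{thm:estimate}. We write $\rho_\tau:=\nu_{o;\tau}$, $J:=J_o$ and $\E:=\E_o$. The letter $C$ denotes constants that depend only on $n,s_0,s_1,s_2,T$.

For $0<s<t$ and $y\in M_s$, define
\[
b_y(\cdot,\tau):=\frac{d\nu_{y;\tau}}{d\rho_\tau},\qquad
\psi_y:=P_t\bigl(\log b_y(\cdot,t)\bigr),\qquad
I(y;t):=\Ent(\nu_{y;t}\,|\,\rho_t).
\]
Inside an expectation, $b$ and $\psi$ stand for $b_{X_s}$ and $\psi_{X_s}$. Relative entropy decays at the rate of the relative Fisher information, so
\[
\Phi(s,t):=\E|\nabla\log b|^2(X_t)=-\partial_tJ(s,t).
\]
Differentiating under the integral sign gives $\nabla I(y;t)=\nabla\psi_y(y)$. By \eqref{eq:Bochner}, for $\tau\in[s,t]$,
\begin{equation}\label{eq:psi}
\E|\nabla\psi|^2(X_\tau)\leq\Phi(s,t),\qquad 2\int_s^t\E\,B(\psi,\psi)(X_\sigma)\,d\sigma\leq\Phi(s,t).
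\end{equation}

\subsection{Estimate in space}

For a function $F(s,t)$, we use the notation
\[
[F]:=\frac1{r^2}\int_{s_1}^{s_2}\int_{r^2}^{2r^2}F(s,s+a)\,da\,ds .
\]

\begin{lem}\label{lem:Phi}
We have $[\Phi]\leq C/r^2$.
\end{lem}

\begin{proof}
Put $F(s):=J(s,s+r^2)$. By \eqref{eq:deBruijn},
\[
0\leq F\leq\frac n2\log\frac T{r^2},\qquad J(s,s+2r^2)\geq F(s+r^2)-\frac n2\log2 .
\]
Hence
\begin{align*}
r^2[\Phi]&=\int_{s_1}^{s_2}\bigl(J(s,s+r^2)-J(s,s+2r^2)\bigr)\,ds\\
&\leq\int_{s_1}^{s_1+r^2}F\,ds+\frac{nT}2\log 2\leq C .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate} (1)]
Define
\[
\bar I(y):=\frac1{r^2}\int_{r^2}^{2r^2}I(y;\tau(y)+a)\,da\quad\text{if }\tau(y)\in[s_1,s_2],
\]
and $\bar I:=0$ at other times. Let $v$ solve $\Box v=-\bar I$, with $v=0$ for $\tau\geq s_2$. The function $v$ is typically of size $\log(1/r)$. We show that its gradient is bounded in $L^2$, independently of $r$.

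Put
\[
\mathbf B:=\int_{s_1}^{s_2}\!\int B(v,v)\,d\rho_\tau\,d\tau,\qquad
Z(s,t):=\int\langle\nabla v,\nabla I(\cdot\,;t)\rangle\,d\rho_s .
\]
Integrating \eqref{eq:Bochner} over $[s_1,s_2]$ gives
\begin{equation}\label{eq:energyv}
\int|\nabla v|^2\,d\rho_{s_1}+2\mathbf B=2\int_{s_1}^{s_2}\!\int\langle\nabla v,\nabla\bar I\rangle\,d\rho_s\,ds=2[Z].
\end{equation}
By \eqref{eq:psi} with $\tau=s$, and by Lemma \ref{lem:Phi},
\begin{equation}\label{eq:gradI}
\int_{s_1}^{s_2}\!\int|\nabla\bar I|^2\,d\rho_\tau\,d\tau\leq[\Phi]\leq\frac C{r^2}.
\end{equation}

To estimate $Z$, consider $\E\langle\nabla v,\nabla\psi\rangle(X_\tau)$ for $\tau\in[s,t]$. At $\tau=s$ it equals $Z(s,t)$. At $\tau=t$ it equals
\[
\iint\langle\nabla v,\nabla b_y\rangle\,d\rho_t\,d\rho_s(y),
\]
which vanishes because $\int b_y\,d\rho_s(y)=1$. Therefore \eqref{eq:Bochner} yields
\[
Z(s,t)=-\int_s^t\E\bigl[2B(v,\psi)-\langle\nabla\bar I,\nabla\psi\rangle\bigr](X_\tau)\,d\tau .
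\]
By the Cauchy-Schwarz inequality and \eqref{eq:psi},
\begin{align*}
|Z(s,t)|\leq{}&\Phi(s,t)^{1/2}\left(2\int_s^t\!\int B(v,v)\,d\rho_\tau\,d\tau\right)^{1/2}\\
&+\Phi(s,t)^{1/2}\left((t-s)\int_s^t\!\int|\nabla\bar I|^2\,d\rho_\tau\,d\tau\right)^{1/2}.
\end{align*}
For a non-negative function $q$ supported in $[s_1,s_2]$, Fubini's theorem gives $[\int_s^tq\,d\tau]\leq2r^2\int q\,d\tau$. Using the Cauchy-Schwarz inequality again, together with Lemma \ref{lem:Phi} and \eqref{eq:gradI}, we find
\[
|[Z]|\leq\frac Cr\left\{(r^2\mathbf B)^{1/2}+\left(r^4\cdot\frac1{r^2}\right)^{1/2}\right\}= C\bigl(\mathbf B^{1/2}+1\bigr).
\]
The powers of $r$ have cancelled. We absorb $\mathbf B^{1/2}$ into the left hand side of \eqref{eq:energyv}, and get $\int|\nabla v|^2\,d\rho_{s_1}\leq C$.

Since $v$ is a solution on $[s_0,s_1]$, the same bound holds at time $s_0$. By \eqref{eq:Poincare}, we conclude that $\Var_{\rho_{s_0}}(v)\leq C$.

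It remains to identify $v$. For $y\in M_{s_0}$, the chain rule for relative entropy gives $\E_yI(X_s;t)=J_y(s,t)+I(y;t)$. Duhamel's formula therefore reads
\[
v(y)=\int_{s_1}^{s_2}J^r_y(s)\,ds+[I(y;t)] .
\]
The last term is non-negative. Its $\rho_{s_0}$-mean is $[J(s_0,t)]$, which is at most $C$ by \eqref{eq:deBruijn}. This proves the estimate.
\end{proof}

\subsection{Estimate in time}\label{sec:time}

In this subsection we assume $\mathcal D\geq0$. For a space-time point $x$, put
\[
S_x:=h+\nabla^2f_x,\qquad F_x(\tau):=\int(|\nabla f_x|^2+H)\,d\nu_{x;\tau}=\int\tr S_x\,d\nu_{x;\tau}.
\]
We have $\partial_\tau f_x=\Delta f_x-|\nabla f_x|^2+H$. From this, \eqref{eq:Bochner} and integration by parts, one obtains the standard extension of Perelman's formulas \cite{P}:
\begin{align*}
\frac d{d\tau}\int f_x\,d\nu_{x;\tau}&=F_x,\\
\frac d{d\tau}F_x&=-\int\bigl(2|S_x|^2+\mathcal D(\nabla f_x)\bigr)\,d\nu_{x;\tau},\\
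\frac d{d\tau}\int H\,d\nu_{x;\tau}&=-\int\bigl(2|h|^2+\mathcal D(0)\bigr)\,d\nu_{x;\tau}.
\end{align*}
Both $F_x$ and $\int H\,d\nu_{x;\tau}$ thus satisfy $q'\leq-2q^2/n$ on $(\tau(x),T]$. Hence
\begin{equation}\label{eq:Fbound}
-\frac n{2(T-\tau)}\leq q(\tau)\leq\frac n{2(\tau-\tau(x))}\qquad\text{for }q=F_x\text{ and }q=\int H\,d\nu_{x;\tau}.
\end{equation}
In particular $\mathcal N_x$ is non-increasing. Since it tends to zero at $\tau(x)$, it is non-positive.

Put $T':=(s_2+T)/2$. The argument for the next lemma is adapted from Section 6 of \cite{B3}; the point is that these two bounds need no entropy assumption.

\begin{lem}\label{lem:L4}
For $a>0$ with $\tau(x)+a<T'$, we have
\[
\int_{\tau(x)+a}^{T'}\int\bigl(|S_x|^2+|\nabla f_x|^4\bigr)\,d\nu_{x;\tau}\,d\tau\leq\frac Ca .
\]
\end{lem}

\begin{proof}
The above formulas and \eqref{eq:Fbound} bound the integrals of $|S_x|^2$ and $|h|^2$ by $C/a$. Hence they also bound that of $|\nabla^2f_x|^2$. For $f=f_x$, integration by parts gives
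\[
\int|\nabla f|^4\,d\nu_{x;\tau}=\int\bigl(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\bigr)\,d\nu_{x;\tau}.
\]
By the Cauchy-Schwarz inequality, the left hand side is at most $(\sqrt n+2)^2\int|\nabla^2f|^2\,d\nu_{x;\tau}$.
\end{proof}

From now on we write $f:=f_o$ and $S:=S_o$. The following identity does not use $\mathcal D\geq0$.

\begin{lem}\label{lem:identity}
For $0<s<t$, we have
\[
(\partial_s+\partial_t)J(s,t)=2\int_s^t\E\,S(\nabla\psi,\nabla\log b)(X_\tau)\,d\tau .
\]
\end{lem}

\begin{proof}
Put $\Delta_f:=\Delta-\nabla f\cdot\nabla$, and let $D_\tau$ be the Lie derivative along $\partial_\tau+\nabla f$. Then
\[
D_\tau\rho=0,\qquad D_\tau g=2S,\qquad D_\tau\psi_y=-\Delta_f\psi_y,\qquad D_\tau b_y=\Delta_fb_y .
\]
Consider
\[
\mathcal E_y(\tau):=\int\langle\nabla\psi_y,\nabla b_y\rangle\,d\rho_\tau=-\int\Delta_f\psi_y\,d\nu_{y;\tau}.
\]
Since $\Delta_f$ is symmetric with respect to $\rho_\tau$, the terms containing it cancel when we differentiate. Thus
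\[
\mathcal E_y'(\tau)=-2\int S(\nabla\psi_y,\nabla\log b_y)\,d\nu_{y;\tau}.
\]
At the final time, $\int\mathcal E_y(t)\,d\rho_s(y)=\Phi(s,t)=-\partial_tJ$. As $\tau\downarrow s$,
\[
\mathcal E_y(\tau)\to-\Delta_f\psi_y(y)=-\int\Delta_{f}b_y(z)\,\log b_y(z)\,d\rho_t(z),
\]
where the last $\Delta_f$ acts on the variable $y$. Integrating by parts in $y$, we see that the $\rho_s$-mean of this limit is
\[
\iint\frac{|\nabla_yb_y(z)|^2}{b_y(z)}\,d\rho_t(z)\,d\rho_s(y),
\]
and this equals $\partial_sJ$ by \eqref{eq:deBruijn}. The identity follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate} (2)]
Put
\[
\alpha(\tau):=\|S\|_{L^2(\rho_\tau)},\qquad\beta(s,\tau):=\bigl(\E|\nabla\log b|^4(X_\tau)\bigr)^{1/4}.
\]
Since $\log b_y=f-f_y$, Lemma \ref{lem:L4} gives, for $s\in[s_1,s_2]$ and $0<a\leq r^2$,
\begin{equation}\label{eq:ab}
\int_{s_1}^{T'}\alpha^2\,d\tau\leq C,\qquad\int_{s+a}^{T'}\beta(s,\tau)^4\,d\tau\leq\frac Ca .
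\end{equation}
By \eqref{eq:Q}, we have $\E|\nabla\psi|^4(X_\tau)\leq\beta(s,t)^4$. Lemma \ref{lem:identity} and H\"older's inequality therefore yield
\[
\left|\frac d{ds}J^r_o(s)\right|\leq\frac2{r^2}\int_{r^2}^{2r^2}\beta(s,s+a)\,da\cdot\int_s^{s+2r^2}\alpha(\tau)\beta(s,\tau)\,d\tau .
\]
The first factor is at most $C/r$ by \eqref{eq:ab}.

We split the second factor into the intervals $[s+a_i,s+2a_i]$, where $a_i:=2^{-i}r^2$ and $i\geq0$. On each of them, \eqref{eq:ab} gives $\int\beta^2\,d\tau\leq C$. The integral of the second factor over $s\in[s_1,s_2]$ is thus at most
\[
C\sum_{i\geq0}\int_{s_1}^{s_2}\left(\int_{s+a_i}^{s+2a_i}\alpha^2\,d\tau\right)^{1/2}ds\leq C\sum_{i\geq0}\sqrt{a_i}\leq Cr .
\]
The product of the two bounds is independent of $r$, and the proof is complete.
\end{proof}

\section{Proof of main results}\label{sec:proof}

We define an integer-valued function on the limit by counting the components of frames. We then show that it governs the growth of $J^r$, so that Theorem \ref{thm:estimate} applies to it.

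\subsection{Convergence of metric flows}\label{sec:conv}

We recall the material from \cite{B2} that we use, with time reversed. A metric flow has complete separable time-slices $(\X_t,d_t)$, and probability measures $\nu_{x;t}$ on $\X_t$ for $t>\tau(x)$. These satisfy $\nu_{x;t}=\int\nu_{y;t}\,d\nu_{x;s}(y)$. They also satisfy a gradient estimate, which implies
\begin{equation}\label{eq:Lip}
W_1(\nu_{x;t},\nu_{y;t})\leq d_s(x,y),\qquad\|\nu_{x;t}-\nu_{y;t}\|_{TV}\leq\frac{C\,d_s(x,y)}{\sqrt{t-s}}
\end{equation}
for $x,y\in\X_s$, with a universal constant $C$. Here $W_1$ is the Wasserstein distance.

The distinguished measures $\nu_t$ have full support. We regard them as $\nu_{o;t}$ for an additional point $o$ with $\tau(o)=0$. Limits of super Ricci flows and their tangent flows satisfy \eqref{eq:conc}, also for $x=o$. Two limits are identified if they are isometric at almost every time.

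\begin{prop}[\cite{B2}, Sections 5 and 6]\label{prop:conv}
Suppose that $(\X^j,\nu^j_t)$ $\mathbb F$-converges to $(\X,\nu_t)$. After passing to a subsequence, there is a Borel set $\mathcal T$ of times, of full measure, with the following properties. For each $t\in\mathcal T$, the slices $\X^j_t$ and $\X_t$ embed isometrically into a complete separable metric space $Z_t$, and $\nu^j_t\to\nu_t$ in $W_1$. If $s<t$ lie in $\mathcal T$, and $y_j\in\X^j_s$ converges to $y\in\X_s$ in $Z_s$, then $\nu_{y_j;t}\to\nu_{y;t}$ in $W_1$.
\end{prop}

This is convergence within a correspondence, along a subsequence for which the exceptional sets of times have summable measures. The last assertion follows from the definition of that convergence, the first inequality in \eqref{eq:Lip}, and the fact that $\nu_s$ has full support.

From now on we consider only $o$ and the points of $\X$ with time in $\mathcal T$. Fix a countable dense set $\mathcal T_0\subset\mathcal T$. To each space-time point $x$ of $\X^j$ or $\X$ we assign
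\[
\iota(x):=\Bigl(\tau(x),\ \bigl((t-\tau(x))_+\,\nu_{x;t}\bigr)_{t\in\mathcal T_0}\Bigr).
\]
This is a point of a separable metrizable space $\mathsf E$, if finite measures on $Z_t$ are given the weak topology. We write $x_j\to x$ if $\iota(x_j)\to\iota(x)$. This holds for $o_j$ and $o$. It also holds whenever $x_j\to x$ in some $Z_s$. In particular, every point of $\X$ is a limit.

Let $x_j\to x$, and let $s\in\mathcal T$ with $s>\tau(x)$. By Proposition \ref{prop:conv} and \eqref{eq:conc}, we have $\nu_{x_j;s}\to\nu_{x;s}$ in $W_1$. By Skorokhod's theorem, there are random points satisfying
\begin{equation}\label{eq:Skorokhod}
y_j\sim\nu_{x_j;s},\qquad y\sim\nu_{x;s},\qquad y_j\to y\ \text{ in }Z_s\text{ almost surely}.
\end{equation}
If also $x_j'\to x$, then we can pass through an intermediate time in $\mathcal T_0$ and use \eqref{eq:Lip}. This gives
\begin{equation}\label{eq:TV}
\|\nu_{x_j;t}-\nu_{x'_j;t}\|_{TV}\to0\qquad\text{for every }t>\tau(x).
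\end{equation}

On a metric flow, a \emph{solution} is a function $u$ with $u(y)=\int u\,d\nu_{y;t}$ for $t>\tau(y)$. The definition of $J_x$ also makes sense there.

\begin{lem}\label{lem:stable}In the situation of Proposition \ref{prop:conv}, let $x_j\to x$. For times in $\mathcal T$, the following hold:
\begin{enumerate}
\item inequalities \eqref{eq:Harnack} and \eqref{eq:subG} pass to the limit;
\item $J_x(s,t)\leq\liminf_jJ_{x_j}(s,t)$;
\item let $u_j$ be $\R^k$-valued solutions on time intervals that converge to $(\tau(x),t_\infty)$. Assume that they are $\Lambda$-Lipschitz on each slice, have mean zero for $\nu_{x_j;t}$, and satisfy \eqref{eq:char} at $x_j$ with constants $\epsilon_j\to\epsilon$. Then there is such a solution on $\X$, which satisfies \eqref{eq:char} at $x$ with constant $\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), test the inequalities with bounded Lipschitz functions on $Z_t$, and then approximate.

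For (2), the joint laws $d\nu_{y;t}(z)\,d\nu_{x_j;s}(y)$ converge weakly on $Z_s\times Z_t$ by \eqref{eq:Skorokhod}. So do the products of their marginals. Relative entropy is jointly lower semicontinuous.

For (3), extend the components of $u_j$ to $\Lambda$-Lipschitz functions on $Z_t$ for $t\in\mathcal T_0$. They are locally bounded, because they have mean zero. Hence they converge pointwise along a subsequence. The solution property then defines a limit $u$ at every time $s\in\mathcal T$ in the interval, and $u_j(y_j)\to u(y)$ whenever $y_j\to y$ in $Z_s$. Inequality \eqref{eq:char} passes to the limit by \eqref{eq:Skorokhod}.
\end{proof}

\subsection{The rank function}

We now let $\X^j=M^j\times[0,T]$ be the flows in Theorem \ref{thm:main1}. Let $\Lambda$, $1/\delta$ and $1/r$ range over the positive integers. Denote by $G^j(k,\Lambda,\delta,r)$ the set of points of $\X^j$ that carry a $(k,\Lambda,\delta,r)$-frame.

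In a separable metric space, every sequence of sets has a subsequence that converges in the sense of Kuratowski (see \S29 in \cite{Ku}). By a diagonal argument, we may assume that all the sequences $\iota(G^j(k,\Lambda,\delta,r))$ converge. Let $G(k,\Lambda,\delta,r)\subset\X$ be the preimage of the closed limit set. Then:
\begin{itemize}
\item every point of $G$ is the limit of a sequence $x_j\in G^j$;
\item if $x_j\to x$, and $x_j\in G^j$ for infinitely many $j$, then $x\in G$.
\end{itemize}
These sets grow when $\Lambda$ or $\delta$ increases, and when $k$ or $r$ decreases. We define the \emph{rank} by
\[
\rk(x):=\max\Bigl\{k\ \Big|\ x\in\bigcup_\Lambda\bigcap_\delta\bigcup_rG(k,\Lambda,\delta,r)\Bigr\}\in\{0,\dots,n\},
\]
and we put
\[
\kappa_x(s):=\int\rk\,d\nu_{x;s}.
\]
The rank is a Borel function of $\iota(x)$. The function $\kappa_x$ is Borel on $\mathcal T$, because $s\mapsto\iota_*\nu_{x;s}$ is a pointwise limit of continuous maps by \eqref{eq:Skorokhod}.

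\begin{lem}\label{lem:upper}
If $x_j\to x$ and $\tau(x)<s<t<T$, then
\[
\limsup_{j\to\infty}J_{x_j}(s,t)\leq\int_{\tau(x)}^s\frac{\kappa_x(\sigma)}{2(t-\sigma)}\,d\sigma .
\]
\end{lem}

\begin{proof}
Let $m_j$ be the measure $d\nu_{x_j;\sigma}\,d\sigma/2(t-\sigma)$ on the points with time $\sigma\in(\tau(x_j),s)$. Define $m$ on $\X$ in the same way. Fix $c\in(0,1)$, and let $E^j_l$ be the set of points $y$ at which $\sF(y;t)$ has $l$ eigenvalues at least $c$. Since $\sF\leq g$,
\[
\sd(\cdot\,;t)\leq nc+\sum_{l=1}^n1_{E^j_l}.
\]
By \eqref{eq:deBruijn} we have $J_{x_j}(s,t)=\int\sd(\cdot\,;t)\,dm_j$. As $c$ is arbitrary, it suffices to prove
\begin{equation}\label{eq:El}
\limsup_jm_j(E^j_l)\leq m(\{\rk\geq l\}).
\end{equation}

Take $\Lambda=\Lambda(n,c)$ from Lemma \ref{lem:rank}, and fix $\delta$. For small $r$, that lemma shows that
\[
E^j_l\cap\{\Lambda T\,\Gamma(\cdot\,;r,t)\leq\delta/2\}\subset G^j(l,\Lambda,\delta,r)
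\]
up to time $s$. By \eqref{eq:Gammaint}, the remaining part of $E^j_l$ has $m_j$-measure at most $C'r^2/\delta$, where $C'$ is independent of $j$ and $r$. Using \eqref{eq:Skorokhod}, the second property of $G$, and Fatou's lemma, we obtain
\[
\limsup_jm_j(E^j_l)\leq m\bigl(G(l,\Lambda,\delta,r)\bigr)+C'r^2/\delta .
\]
Letting $r\to0$ and then $\delta\to0$ proves \eqref{eq:El}.
\end{proof}

The upper bound is attained at small scales:

\begin{prop}\label{prop:asymp}
If $x_j\to x$ and $\tau(x)<s_1<s_2<T$, then
\[
\lim_{r\to0}\limsup_{j\to\infty}\left|\frac1{\log(1/r)}\int_{s_1}^{s_2}J^r_{x_j}(s)\,ds-\int_{s_1}^{s_2}\kappa_x(s)\,ds\right|=0 .
\]
\end{prop}

\begin{proof}
Put $a_0:=\frac12\min\{s_1-\tau(x),T-s_2\}$. Let $q$ be any measurable function with values in $[0,n]$, and let $0<a<a_0$. Then
\begin{equation}\label{eq:shift}
\int_{s_1}^{s_2}\!\int_{\tau(x)}^s\frac{q(\sigma,s+a-\sigma)}{2(s+a-\sigma)}\,d\sigma\,ds
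=\int_a^{a_0}\!\int_{s_1}^{s_2}q(\sigma,\theta)\,d\sigma\,\frac{d\theta}{2\theta}+O(1),
\end{equation}
uniformly in $a$ and $q$. To see this, substitute $\theta=s+a-\sigma$. The range $\theta>a_0$ contributes $O(1)$. For $\theta\leq a_0$, the variable $\sigma$ runs over a translate of $[s_1,s_2]$, and removing the translation changes the inner integral by at most $n\theta$. The same formula holds with $\tau(x_j)$ in place of $\tau(x)$ for large $j$.

We apply Lemma \ref{lem:upper}, and then \eqref{eq:shift} with $q=\kappa_x(\sigma)$. This gives
\[
\limsup_j\int_{s_1}^{s_2}J^r_{x_j}\,ds\leq\log(1/r)\int_{s_1}^{s_2}\kappa_x\,ds+O(1).
\]

For the lower bound we use \eqref{eq:deBruijn}, and \eqref{eq:shift} with
\[
q_j(\sigma,\theta):=\E_{x_j}\sd(X_\sigma;\sigma+\theta).
\]
By Fatou's lemma, it is enough to show
\begin{equation}\label{eq:lower}
\liminf_{\theta\to0}\liminf_{j\to\infty}\int_{s_1}^{s_2}q_j(\sigma,\theta)\,d\sigma\geq\int_{s_1}^{s_2}\kappa_x\,ds .
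\end{equation}

Fix $\delta$. Let $\rk_\theta(y)$ be the largest $k$ such that $y\in G(k,\Lambda,\delta,r')$ for some $\Lambda$ and some $r'>\sqrt{2\theta}$; put $\rk_\theta(y)=0$ if there is none. As $\theta\downarrow0$, this function increases to a limit that is at least $\rk(y)$.

Take $s\in\mathcal T\cap[s_1,s_2]$ and $y\in\X_s$. Put $\sigma:=s+\delta\theta$ and $t:=\sigma+\theta$. Choose points $y_j'\to y$ that carry frames realizing $\rk_\theta(y)$. Using $\Gamma\geq0$ and then Lemma \ref{lem:frame}, we get
\[
\E_{y'_j}\sd(X_\sigma;t)\geq\frac{t-\sigma}{t-\tau(y_j')}\,\sd(y_j';t)\geq\frac{\rk_\theta(y)}{(1+\delta)^2}-o(1)
\]
as $j\to\infty$. By \eqref{eq:TV}, the same lower bound holds for every sequence $y_j\to y$. From \eqref{eq:Skorokhod} and the Markov property, we deduce
\[
\liminf_jq_j(s+\delta\theta,\theta)\geq(1+\delta)^{-2}\int\rk_\theta\,d\nu_{x;s}.
\]
We integrate over $s$, and let $\theta\to0$ and then $\delta\to0$. This proves \eqref{eq:lower}.
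\end{proof}

\subsection{Constancy of the rank}

We now combine Proposition \ref{prop:asymp} with Theorem \ref{thm:estimate}. Put $k(s):=\kappa_o(s)$.

\begin{prop}\label{prop:const}
For almost every $s$, we have $\rk=k(s)$ at $\nu_s$-almost every point, and $\kappa_x(s)=k(s)$ for all $x$ with $\tau(x)<s$. If $\mathcal D\geq0$ for every $j$, then $k(s)$ is almost everywhere constant.
\end{prop}

\begin{proof}
Let $s_0\in\mathcal T_0$ and $s_0<s_1<s_2<T$. For $y\in\X_{s_0}$, put
\[
W(y):=\int_{s_1}^{s_2}\kappa_y(s)\,ds.
\]
We divide the inequality in Theorem \ref{thm:estimate} (1) by $\log(1/r)$. Then we let $j\to\infty$, and afterwards $r\to0$. By \eqref{eq:Skorokhod}, Proposition \ref{prop:asymp} and Fatou's lemma,
\[
\iint|W(y)-W(y')|\,d\nu_{s_0}(y)\,d\nu_{s_0}(y')=0 .
\]
The function $W$ is continuous by \eqref{eq:Lip}. Hence it is everywhere equal to its mean, which is $\int_{s_1}^{s_2}k(s)\,ds$.

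Since $s_1$ and $s_2$ are arbitrary, each $y\in\X_{s_0}$ satisfies $\kappa_y=k$ almost everywhere on $(s_0,T)$. The slices are separable, and $\kappa_y(s)$ is continuous in $y$. So for almost every $s$, we have $\kappa_y(s)=k(s)$ simultaneously for all $s_0\in\mathcal T_0\cap(0,s)$ and all $y\in\X_{s_0}$. For such $s$, the reproduction formula gives $\kappa_x(s)=k(s)$ whenever $\tau(x)<s$.

For such $s$, let $\phi$ be a bounded Lipschitz function on $\X_s$. By \eqref{eq:conc},
\begin{align*}
\int|\rk-k(s)|\,d\nu_s&=\iint|\rk(z)-\kappa_y(s)|\,d\nu_{y;s}(z)\,d\nu_{s_0}(y)\\
&\leq2\|\rk-\phi\|_{L^1(\nu_s)}+\operatorname{Lip}(\phi)\sqrt{c_n(s-s_0)} .
\end{align*}
We let $s_0\uparrow s$, and then $\phi\to\rk$ in $L^1(\nu_s)$. This proves the first assertion. In particular, $k(s)$ is an integer for almost every $s$.

If $\mathcal D\geq0$, Theorem \ref{thm:estimate} (2) shows that the means of $J^r_{o_j}$ over any two subintervals of $[s_1,s_2]$ differ by at most $C$. By Proposition \ref{prop:asymp}, the means of $k$ over the two subintervals coincide. Hence $k$ is almost everywhere constant.
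\end{proof}

\subsection{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}

To identify the tangent flows, we use the following criterion. Here $\gamma_{p,\theta}$ denotes the Gaussian measure on $\R^k$ with mean $p$ and covariance $2\theta I_k$.

\begin{lem}\label{lem:Euclid}
Let $(\Y,\nu_t)$ be a metric flow over $(0,\infty)$ as in Subsection \ref{sec:conv}. Assume the following for all $s<t$ in a set of full measure:
\begin{enumerate}
\item inequalities \eqref{eq:Harnack} and \eqref{eq:subG} hold;
\item $J_o(s,t)\leq\frac k2\log\frac t{t-s}$;
\item there is an $\R^k$-valued solution $u$, with mean zero and $\Lambda$-Lipschitz on each slice, which satisfies \eqref{eq:char} at $o$ with $\epsilon=0$.
\end{enumerate}
Then $u$ is an isometry from $(\Y,\nu_t)$ onto the static flow $(\R^k,\gamma_{0,t})$.
\end{lem}

\begin{proof}
Put $\theta:=t-s$. By (3) and continuity in $y$,
\[
u_*\nu_{y;t}=\gamma_{u(y),\theta}\qquad\text{for all }y\in\Y_s .
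\]
Letting $s\to0$ and using \eqref{eq:conc}, we also get $u_*\nu_t=\gamma_{0,t}$.

Let $y,y'\in\Y_s$. We apply \eqref{eq:Harnack} to $\phi=e^{\xi\cdot u}$ with $\xi=(u(y')-u(y))/2\theta$. A Gaussian computation gives
\begin{equation}\label{eq:1Lip}
|u(y)-u(y')|\leq d_s(y,y').
\end{equation}

We turn to the reverse inequality. Push-forward does not increase relative entropy, so
\[
J_o(s,t)\geq\int\Ent(\gamma_{u(y),\theta}\,|\,\gamma_{0,t})\,d\nu_s(y)=\frac k2\log\frac t{t-s}.
\]
By (2), equality holds. Hence, for almost every $y$, the density of $\nu_{y;t}$ with respect to $\nu_t$ is a function of $u$. It must then be $(d\gamma_{u(y),\theta}/d\gamma_{0,t})\circ u$. For almost all $y,y'$, this implies
\[
\Ent(\nu_{y';t}\,|\,\nu_{y;t})=\frac{|u(y)-u(y')|^2}{4\theta}.
\]
Let $\phi$ be $1$-Lipschitz and $\lambda>0$. By \eqref{eq:subG} and the variational formula for entropy,
\[
P_t\phi(y')-P_t\phi(y)\leq\frac{|u(y)-u(y')|^2}{4\theta\lambda}+\lambda\theta .
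\]
Optimizing over $\lambda$ gives $W_1(\nu_{y;t},\nu_{y';t})\leq|u(y)-u(y')|$. Together with \eqref{eq:conc} and Jensen's inequality, this yields
\begin{align*}
\iint d_t\,d\nu_t\,d\nu_t&\leq\iint|u(y)-u(y')|\,d\nu_s(y)\,d\nu_s(y')+\sqrt{c_n\theta}\\
&\leq\iint|u(z)-u(z')|\,d\nu_t(z)\,d\nu_t(z')+\sqrt{c_n\theta}.
\end{align*}
Now let $s\uparrow t$. Since $\nu_t$ has full support, equality holds in \eqref{eq:1Lip} everywhere on $\Y_t$. The image $u(\Y_t)$ is closed and has full Gaussian measure, so it is $\R^k$. We have already seen that $u$ maps the measures $\nu_{y;t}$ and $\nu_t$ to the Euclidean ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $t_0\in\mathcal T$ be a Lebesgue point of $k(\cdot)$, and let $x\in\X_{t_0}$ satisfy $\rk(x)=k(t_0)=:k$. By Proposition \ref{prop:const}, almost every point is of this kind. Let $\Y$ be a tangent flow at $x$, obtained from scales $r_i\to0$.

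By Lemma \ref{lem:stable} (1), applied first to $\X^j\to\X$ and then to the blow-up sequence, $\Y$ satisfies hypothesis (1) of Lemma \ref{lem:Euclid}.

By Lemma \ref{lem:stable} (2), Lemma \ref{lem:upper} and Proposition \ref{prop:const}, for almost all $s$ and $t$ with $s<t$,
\[
J_x(t_0+r_i^2s,\,t_0+r_i^2t)\leq\int_0^s\frac{k(t_0+r_i^2\sigma)}{2(t-\sigma)}\,d\sigma .
\]
The right hand side tends to $\frac k2\log\frac t{t-s}$, since $t_0$ is a Lebesgue point. The quantity $J$ is scale invariant. So a second application of Lemma \ref{lem:stable} (2) gives hypothesis (2).

Since $\rk(x)=k$, there are $\Lambda$, $\delta_i\to0$ and $R_i$ such that
\[
x\in G(k,\Lambda,\delta_i,R_i),\qquad R_i/r_i\to\infty .
\]
For each $i$, take frames at points $x_j\to x$, normalized to vanish at $x_j$. By Lemma \ref{lem:frame} and Lemma \ref{lem:stable} (3), they produce a $\Lambda$-Lipschitz solution $u_i$ on $\X$ over $(t_0,t_0+R_i^2)$. It has mean zero, and satisfies \eqref{eq:char} at $x$ with $\epsilon=3\Lambda\sqrt{\delta_i}$. These properties hold for $u_i/r_i$ on the rescaled flow. Applying Lemma \ref{lem:stable} (3) to the blow-up sequence gives hypothesis (3).

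Thus $\Y=\R^k$ by Lemma \ref{lem:Euclid}.
\end{proof}

For the remaining statement we need Krylov's inequality (see Chapter 2 of \cite{Kr}). Let $Y$ be a continuous martingale in $\R^n$ with $d\langle Y\rangle=2A\,d\tau$ and $\tr A\leq\Lambda^2$. Then every Borel function $\phi\geq0$ on $\R^n\times[0,T]$ satisfies
\begin{equation}\label{eq:Krylov}
\E\int_0^T(\det A)^{\frac1{n+1}}\,\phi(Y_\tau,\tau)\,d\tau\leq C(n,\Lambda,T)\,\|\phi\|_{L^{n+1}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The first statement follows from Proposition \ref{prop:const}. The number $k$ is determined by $\X$. Hence it suffices to prove the second statement along a subsequence of any given subsequence.

Suppose that $k\leq n-1$. Since the Nash entropy is non-positive, \eqref{eq:JN} and Lemma \ref{lem:upper} give
\[
\limsup_j\mathcal N_{o_j}(t)\leq\frac{k-n}2\log\frac t{t-s}.
\]
Letting $s\uparrow t$, we find $\mathcal N_{o_j}(t)\to-\infty$.

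Suppose that $k=n$. Pick $s\in\mathcal T$ and $x\in\X_s$ with $\rk(x)=n$. Then $x\in G(n,\Lambda,\delta,r)$ for some parameters with $3\Lambda\sqrt\delta\leq1/8$ and $s+r^2<T$. Let $u_j$ be corresponding frames at points $x_j\to x$. Below, $\tau$ ranges over $U:=[s+r^2/2,s+3r^2/4]$, and all constants are independent of $j$.

Put $f_j:=f_{o_j}$, and let $e_j(\tau):=\int f_j\,d\nu_{o_j;\tau}$. By \eqref{eq:Poincare} and \eqref{eq:Fbound}, the variance of $f_j$ is bounded. Hence the sets
\[
\Omega_{j,\tau}:=\{f_j\leq e_j(\tau)+L\}\subset M^j_\tau
\]
satisfy
\[
\nu_{o_j;\tau}(\Omega_{j,\tau}^c)\leq C/L^2,\qquad\vol(\Omega_{j,\tau})\leq e^{e_j(\tau)+L}.
\]
Choose $y_j\in M^j_s$ converging to $x$ in $Z_s$. The unit ball around $y_j$ has $\nu_{o_j;s}$-measure bounded from below. Averaging \eqref{eq:Harnack} over this ball gives $\nu_{y_j;\tau}(\Omega_{j,\tau}^c)\leq C/L$. By \eqref{eq:TV}, we can therefore fix $L$ so that
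\[
\nu_{x_j;\tau}(\Omega_{j,\tau})\geq3/4
\]
for all $\tau\in U$ and all large $j$. By Lemma \ref{lem:frame}, the Gram matrix of $u_j$ satisfies $|A-I_n|\leq1/2$ with $\nu_{x_j;\tau}$-probability at least $3/4$.

We apply \eqref{eq:Krylov} to the martingale $u_j(X_\tau)$ started at $x_j$, and to the indicator function of $\bigcup_{\tau\in U}u_j(\Omega_{j,\tau})\times\{\tau\}$. For some $c>0$, we obtain
\[
c\leq\int_U|u_j(\Omega_{j,\tau})|\,d\tau\leq\Lambda^ne^L\int_Ue^{e_j(\tau)}\,d\tau .
\]
Thus $e_j$ is bounded from below at some time in $U$. By \eqref{eq:Fbound}, its derivative is bounded on compact subsets of $(0,T)$. Hence $\mathcal N_{o_j}(t)$ is bounded from below for each $t\in(0,T)$. It is also non-positive, and this completes the proof.
\end{proof}

\section{Comparisons with other structure theorems}\label{sec:comp}

We finally place the proof among the known methods, and examine the sharpness of the statements.

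\subsection{Non-collapsed flows}

In \cite{B3} and \cite{KS2}, the entropy bound makes the flow almost self-similar at most scales, and this drives the analysis. Along a collapsing sequence the Nash entropy diverges. By \eqref{eq:JN}, the quantity $J$ is essentially the difference of two Nash entropies, in which the divergence cancels. Its bound \eqref{eq:deBruijn} comes from Bamler's gradient estimate for the heat kernel \cite{B1}, and needs only the super Ricci flow inequality. In particular, Theorem \ref{thm:main1} uses none of the additional hypotheses of \cite{KS1}.

The conclusion is necessarily weaker than that of Theorem \ref{thm:Bamler}. The product of a flat torus with a Ricci flat K3 surface of small diameter shows that the curvature can blow up near every regular point of a collapsed limit.

\subsection{Static limit spaces}

Colding-Naber \cite{CN} compare small balls along a minimizing geodesic. Bru\`e-Semola \cite{BS} transport them by flows of Sobolev vector fields. Both arguments rely on volume doubling, which is not available for super Ricci flows. Theorem \ref{thm:estimate} replaces the logarithm of the measure of a small ball by $J^r$, whose growth rate is a form of R\'enyi's information dimension \cite{R}.

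Several ingredients have precedents. The bound for $Z$ in Section \ref{sec:est} is a parabolic commutator estimate, in the spirit of Ambrosio-Trevisan \cite{AT}. For a static manifold with its invariant measure, the constancy of $\mathcal E_y$ in Lemma \ref{lem:identity} is the conservation of energy along Schr\"odinger bridges (see e.g.\ \cite{Co}). Frames are a version of the splitting maps of \cite{CC} and \cite{B3}. Reading the dimension from the rank of gradients is familiar from Dirichlet form theory \cite{Hi}.

\subsection{Examples and discussion}\label{sec:examples}

Every $k\in\{0,\dots,n\}$ occurs for Ricci flows, as collapsing flat tori show. The exceptional set in Theorem \ref{thm:main1} can be non-empty: flat Klein bottles collapse to an interval, and the tangent flows at its endpoints are half-lines.

The condition $\mathcal D\geq0$ cannot be dropped from Theorem \ref{thm:main2}. On the two-torus, the family
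\[
dx^2+\varphi_j(\tau)^2dy^2
\]
is a backward super Ricci flow whenever $\varphi_j$ is non-increasing. If $\varphi_j$ converges to the indicator function of $[0,T/2]$, then $k(t)$ jumps from $2$ to $1$. On the unit sphere, $\varphi_j(\tau)g_{S^2}$ is a backward super Ricci flow whenever $\varphi_j'\leq2$. If $\varphi_j$ converges to $2(\tau-T/2)_+$, then $k(t)$ jumps from $0$ to $2$.

We have not proved that the time-slices of the limit are rectifiable, and we have no bound on the singular set beyond its having measure zero. These are the natural next questions for collapsed flows.

\begin{thebibliography}{KS2}

\bibitem[AT]{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014), 1179--1234.

\bibitem[ACT]{ACT} M. Arnaudon, K. A. Coulibaly and A. Thalmaier, \emph{Brownian motion with respect to a metric depending on time: definition, existence and applications to Ricci flow}, C. R. Math. Acad. Sci. Paris 346 (2008), 773--778.

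\bibitem[B1]{B1} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[B2]{B2} R. H. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023), 1121--1277.

\bibitem[B3]{B3} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BS]{BS} E. Bru\`e and D. Semola, \emph{Constancy of the dimension for $\mathrm{RCD}(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020), 1141--1204.

\bibitem[CC]{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I, III}, J. Differential Geom. 46 (1997), 406--480; 54 (2000), 37--74.

\bibitem[Ch]{Ch} L.-J. Cheng, \emph{Diffusion semigroup on manifolds with time-dependent metrics}, Forum Math. 29 (2017), 775--798.

\bibitem[CN]{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

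\bibitem[Co]{Co} G. Conforti, \emph{A second order equation for Schr\"odinger bridges with applications to the hot gas experiment and entropic transportation cost}, Probab. Theory Related Fields 174 (2019), 1--47.

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem[HN]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014), 1543--1561.

\bibitem[Hi]{Hi} M. Hino, \emph{Energy measures and indices of Dirichlet forms, with applications to derivatives on some fractals}, Proc. Lond. Math. Soc. 100 (2010), 269--302.

\bibitem[Kr]{Kr} N. V. Krylov, \emph{Controlled diffusion processes}, Springer, 1980.

\bibitem[KS1]{KS1} K. Kunikawa and Y. Sakurai, \emph{Liouville theorem for heat equation along ancient super Ricci flow via reduced geometry}, arXiv:2005.04882.

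\bibitem[KS2]{KS2} K. Kunikawa and Y. Sakurai, \emph{Almost splitting and quantitative stratification for super Ricci flow}, preprint, 2023.

\bibitem[Ku]{Ku} K. Kuratowski, \emph{Topology, Vol. I}, Academic Press, 1966.

\bibitem[L]{L} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010), 485--534.

\bibitem[MT]{MT} R. J. McCann and P. M. Topping, \emph{Ricci flow, entropy and optimal transportation}, Amer. J. Math. 132 (2010), 711--730.

\bibitem[M]{M} R. M\"uller, \emph{Monotone volume formulas for geometric flows}, J. Reine Angew. Math. 643 (2010), 39--57.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[R]{R} A. R\'enyi, \emph{On the dimension and entropy of probability distributions}, Acta Math. Acad. Sci. Hungar. 10 (1959), 193--215.

\end{thebibliography}

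\end{document}
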